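# The sharp computational threshold of sparse PCA, by reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cai, Ma and Wu determined the minimax rate of sparse PCA, but their efficient estimator needs a much stronger signal than their optimal one. We locate the boundary of efficient estimation, including its constant. Consider $n\gtrsim p$ samples from $N(0,I_p+\theta vv^\top)$, where $v$ is $p^\alpha$-sparse and $1/2<\alpha<1$. Above $n\theta^2=p$, the minimax rate is attained in polynomial time. Below it, no polynomial-time estimator correlates with $v$, provided that it is hard to find a planted sparse vector in a random subspace of some dimension $o(p)$. To our knowledge this is the first reduction that derives the spectral threshold from a hardness assumption containing no sharp constant.

The same method shows that the spiked covariance and spiked Wigner models are computationally equivalent for all $n\gtrsim p$. This completes the planted clique lower bound for sparse PCA in that range. Finally, we reduce sparse PCA with $p\gg n$ tightly to tensor PCA of every order.

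## 1. Introduction

### 1.1 Models

Throughout, $v\in\mathbb R^p$ is an unknown unit vector and $p\to\infty$. The other parameters may depend on $p$.

- **Cov$(n,\lambda)$.** We observe an $n\times p$ matrix $X$ with independent $N(0,I+\theta vv^\top)$ rows. Here $\theta=\lambda\gamma$ and $\gamma=\sqrt{p/n}$, so $\lambda^2=n\theta^2/p$.
- **Wig$(\lambda)$.** We observe $Y=\lambda vv^\top+W$, where $W$ is a GOE matrix with off-diagonal variance $1/p$. For this model we set $\gamma=\theta=0$.
- **Sub$(d,\tau)$.** We observe a uniformly random $d$-dimensional subspace containing $\tilde v$. The vector $\tilde v$ is obtained from $v$ by running Brownian motion on the unit sphere, with generator $\Delta/(2p)$, for time $\tau$. Thus $\mathbb E\|\tilde v-v\|^2\le\tau$. The case $\tau=0$ is the usual planted vector problem.

The *null* model is $\lambda=0$. A sequence of Cov or Wig models is *subcritical* if $0<|\lambda|\le 1-c$ for some constant $c>0$ and, for Cov, also $n\ge cp$ and $1+\theta\ge c$. The loss of a unit vector $\hat v$ is
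$$L(\hat v,v)=\|\hat v\hat v^\top-vv^\top\|_F^2=2-2\langle\hat v,v\rangle^2 .$$

### 1.2 What was known

**Minimax rates.** For $k$-sparse $v$, the minimax risk has order $\frac{1+\theta}{n\theta^2}k\log\frac{ep}k$ under mild conditions. Cai, Ma and Wu [CMW13] proved the analogue for every rank. Their polynomial-time estimator requires $n\theta^2\gtrsim k^2\log(p\vee n)$.

**Hardness by reduction.** Berthet and Rigollet [BR13] first derived a computational gap from the planted clique conjecture. For the Gaussian model, see [GMZ17, BBH18, BB19]. These results determine exponents, and even the exponents were incomplete. Write $n=p^g$ and $k=p^\alpha$. For $g\ge1$, tight hardness was known for $g=1$, for $g\ge3$, and for $\alpha\le g/6$ when $1<g<3$. The remaining region is marked as open in [BH25, Figure 1]. In that paper, Bresler and Harbuzova proposed a bijective equivalence between Cov and Wig, and proved equivalence on part of the parameter range.

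**The sharp threshold.** Ordinary PCA correlates with $v$ when $\lambda>1$ [BBP05, P07]. For $\sqrt p\ll k\ll p$, this "BBP threshold" is believed to be the exact limit of efficient algorithms. The evidence comes from restricted classes of algorithms, namely message passing [LKZ15] and low-degree polynomials [BKW20, DKWB24]. Nagda and Wein [NW26] note that "existing reduction-based hardness for the spiked Wigner model does not reach all the way to the sharp threshold $\lambda=1$."

**Planted sparse vectors.** Up to logarithms, the best known algorithm for Sub$(d,0)$ with a $k$-sparse Bernoulli–Gaussian vector requires $kd\ll p^{3/2}$. Mao and Wein [MW21] proved this guarantee and a matching low-degree lower bound. They conjectured that the problem is hard when $kd\gg p^{3/2}$.

### 1.3 Results

Write $A\to B$ if there is a randomized algorithm with the following properties.

- It runs in time polynomial in $n$ and $p$, and knows the parameters but not $v$.
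- Given a sample of $A$ with signal $v$, its output is within $o(1)$ in total variation (TV) of a sample of $B$ with the *same* signal, uniformly over all unit vectors $v$.

Such a reduction preserves every prior and every structural assumption on $v$. As is customary, we allow exact real arithmetic, eigendecomposition and Gaussian sampling.

**Theorem 1.** *If $d=o(p)$ and $\tau=o(1)$, then $\mathrm{Sub}(d,\tau)\to B$ for every subcritical Cov or Wig model $B$.*

To apply this, let $k=o(p)$, and let $\Pi$ be a prior under which $v$ is $k$-sparse with probability tending to one.

**Hypothesis PSV for $\Pi$.** *For some $d=o(p)$ and $\tau=o(1)$, every polynomial-time algorithm given $\mathrm{Sub}(d,\tau)$ with $v\sim\Pi$ satisfies $\mathbb P(L(\hat v,v)\le 0.1)\to0$.*

For the Bernoulli–Gaussian prior with $k\asymp p^\alpha$ and $1/2<\alpha<1$, hardness is expected already for $d=p^{3/2-\alpha+\epsilon}$ and $\tau=0$. We need it only for, say, $d=p/\log\log p$ and $\tau=1/\log\log p$. Allowing noise matters for discrete priors, whose noiseless version is solved by lattice reduction (see [MW21, Section 2]).

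**Corollary 1 (sharp threshold).** *Let $cp\le n\le p^{O(1)}$, $k=o(p)$, $\theta>0$ and $n\theta^2/p\to\ell\in(0,\infty)$.*

*(a) If $\ell<1$ and PSV holds for $\Pi$, then every polynomial-time estimator has $\mathbb E L(\hat v,v)\to2$ under $\Pi$. This is the risk of a random guess.*

*(b) If $\ell>1$, a polynomial-time estimator attains $L(\hat v,v)=O_P\big(k\log(ep/k)/(n\theta^2)\big)$, uniformly over $k$-sparse $v$.*

*(c) Let $\ell<1$ and let the prior be arbitrary. A polynomial-time test that detects the spike with vanishing error yields one that distinguishes $\mathrm{Sub}(d,\tau)$ from a uniformly random subspace with vanishing error, for all $d=o(p)$ and $\tau=o(1)$.*

Parts (a) and (c) also hold for Wig and for negative spikes. Part (b) uses known ideas and is included to show that the bound is sharp. The unrestricted minimax risk tends to zero for every $\ell>0$.

Mao and Wein state their conjecture for algorithms that succeed with high probability. Under that form, the proof of (a) rules out achieving constant correlation with high probability.

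**Theorem 2 (equivalence of Cov and Wig).**

*(a) If $n/p\to\infty$, there is a sequence $\epsilon_p\to0$ such that, whenever $0<|\lambda|\le1-c$,*
$$\mathrm{Wig}(\lambda)\to\mathrm{Cov}(n,\pm(1-\epsilon_p)\lambda),\qquad \mathrm{Cov}(n,\lambda)\to\mathrm{Wig}(\pm(1-\epsilon_p)\lambda).$$

*(b) For every $c>0$ there is $c_1>0$ with the following property. If $n,n'\ge cp$ and $0\ne\lambda\to0$, then each of $\mathrm{Wig}(\lambda)$ and $\mathrm{Cov}(n,\lambda)$ reduces to each of $\mathrm{Wig}(\pm c_1\lambda)$ and $\mathrm{Cov}(n',\pm c_1\lambda)$. These reductions also map null to null, up to $o(1)$ in TV.*

Part (b) gives the equivalence proposed in [BH25] on the whole hard region, for every $g\ge1$.

**Corollary 2.** *Assume the planted clique conjecture. Fix $g\ge1$, $\alpha\in(0,1)$, $0<\beta<\min(\alpha,1/2)$ and the sign of $\theta$. There is a sequence of parameters with*
$$n=\lceil p^g\rceil,\qquad k=p^{\alpha+o(1)},\qquad |\theta|\sqrt n=p^{\beta+o(1)}$$
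*along which no polynomial-time algorithm detects $k$-sparse spikes with vanishing error, or achieves constant correlation with them with high probability.*

Our last result concerns $p\gg n$. In order-$r$ tensor PCA [MR14], one observes $\beta u^{\otimes r}+G$, where $u\sim N(0,I_n)$ and $G$ has independent $N(0,1)$ entries. The conjectured computational threshold is $\beta=n^{-r/4+o(1)}$. Write the Cov data as $X=\sqrt\theta\,uv^\top+Z$, with $Z$ standard Gaussian.

**Theorem 3.** *Fix $r\ge3$. Let $n\to\infty$, $p\ge n^{3r+1}$ and $0\le\theta\le k\le\sqrt p$. Let $v=\mathbf 1_S/\sqrt k$ with $|S|=k$. A polynomial-time algorithm, which does not use $S$, $k$ or $\theta$, maps $X$ to a tensor $T$ such that $(u,T)$ is within $o(1)$ in TV of $(u,\beta u^{\otimes r}+G)$, where*
$$\beta=\frac{k}{\sqrt{2p}}\Big(\frac{\theta}{rk}\Big)^{r/2}.$$

At the sparse PCA boundary $k=\sqrt p$, $\theta=k/\sqrt n$, this gives $\beta\asymp n^{-r/4}$.

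The bipartite planted clique conjecture [BB20] concerns a random $n\times p$ bipartite graph of density $1/2$, with $n$ and $p$ polynomially related. It states that a planted $k_0\times k$ biclique cannot be detected in polynomial time if $k_0=o(\sqrt n)$ and $k=o(\sqrt p)$.

**Corollary 3.** *Under the bipartite planted clique conjecture, detection in order-$r$ tensor PCA is hard at $\beta=n^{-r/4-\epsilon}$, for all $r\ge3$ and $\epsilon>0$.*

The earlier tight reductions to tensor PCA that we know of start from higher-order problems: hypergraph planted clique [BB20] or noisy XOR [BH26].

**Scope.** The three theorems are unconditional, while the hardness corollaries are conditional. The sharp constant is derived from PSV, and we do not know how to derive it from planted clique. The model Sub$(d,0)$ is the degenerate case $\theta=-1$, $n=p-d$ of Cov, so Theorem 1 says that hardness of this one case implies hardness throughout the subcritical region. We do not prove a sharp threshold for $n=o(p)$.

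### 1.4 Method

In Cov and Wig, the eigenvalues carry no information about $v$, so a reduction can sample them itself. It then has to produce an orthonormal basis in which the coordinates of $v$ follow a specific Bingham distribution. We do this with random rotations that do not depend on $v$. The main tool, Lemma 6, steers one Bingham law to any nearby one at a small cost in signal strength.

Several ideas are borrowed. Attaching a fresh spectrum to planted eigenvectors is the spectral planting of [BKW20]. Our rotations resemble Kac's walk and the eigenvector flow of [BY17]. The envelope in Lemma 4 is that of [KGM18].

## 2. Reductions as rotations

For $a\in\mathbb R^p$, write $\bar a$ for the average of its entries, $\operatorname{var}(a)=\overline{a^2}-\bar a^2$, and $\operatorname{osc}(a)=\max_i a_i-\min_i a_i$. Products of vectors are entrywise. "Whp" means with probability tending to one.

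In Cov, put $Y=(X^\top X/n-I)/\gamma$. We can resample $X$ from $Y$ without knowing $v$: take any $n\times p$ matrix with the right Gram matrix and multiply it on the left by a Haar orthogonal matrix. So we work with $Y$ in both models. In both, the likelihood ratio against the null is a constant times
$$\exp\Big(\frac{p\lambda}{2(1+\theta)}\,v^\top Yv\Big).\tag{1}$$

Let $\mathbb S=\{x\in\mathbb R^p:\|x\|^2=p\}$. Densities and $L^1$ norms on $\mathbb S$ refer to the uniform probability measure. The *Bingham law* $\pi_a$ has density proportional to $\exp(\frac12\sum_i a_ix_i^2)$.

For a law $\pi$ on $\mathbb S$, let $F_v(\pi)$ be the law of the orthogonal matrix $O$ obtained by drawing $x\sim\pi$ and then drawing $O$ uniformly subject to $\sqrt p\,O^\top v=x$. Equivalently, $\sqrt p\,O^\top v\sim\pi$, and the law of $O$ is invariant under left multiplication by the stabilizer of $v$.

If $R$ is an independent random orthogonal matrix, write $R\pi$ for the law of $Rx$. Then
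$$O\sim F_v(\pi)\ \Rightarrow\ OR^\top\sim F_v(R\pi),\qquad \mathrm{TV}(F_v(\pi),F_v(\pi'))\le \mathrm{TV}(\pi,\pi').\tag{2}$$

**Lemma 1.** *In Cov or Wig, write $Y=O\operatorname{diag}(y)O^\top$. Order $y$ so that $a=\lambda y/(1+\theta)$ is nondecreasing, and choose $O$ uniformly among the valid eigenbases. Then the law of $y$ does not depend on $v$, and given $y$ we have $O\sim F_v(\pi_a)$.*

*Proof.* Under the null, $O$ is Haar and independent of $y$. By (1), the spike tilts this law by $\exp(\frac12\sum_i a_ix_i^2)$, where $x=\sqrt p\,O^\top v$. The Haar average of this factor does not depend on $v$. ∎

We call $a$ the *parameter vector* of the sample. The reductions in Theorems 1 and 2 have three steps.

1. Simulate the target model with signal $e_1$. Keep its eigenvalues $y^*$ and its parameter vector $a^*$.
2. From the input, construct $O$ whose conditional law is close to $F_v(\pi_{a^*})$.
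3. Output $O\operatorname{diag}(y^*)O^\top$.

By Lemma 1, only step 2 introduces error.

### Regular parameter vectors

For $a\in\mathbb R^p$, let $z(a)>\max_i a_i$ be the unique solution of $\frac1p\sum_i(z-a_i)^{-1}=1$. It is the top eigenvalue of $\operatorname{diag}(a)+\mathbf 1\mathbf 1^\top/p$. The *profile* of $a$ is the vector
$$f_i=\frac1{z(a)-a_i},\qquad \bar f=1 .$$
It satisfies
$$f_i-f_j=f_if_j(a_i-a_j).\tag{3}$$
Call $a$ *$K$-regular* if $1/K\le f_i\le K$ for all $i$. This implies $\operatorname{osc}(a)\le K$.

**Lemma 2.** *Let $a$ be $K$-regular. Then $\rho a$ is $K$-regular for $0<\rho\le1$. Also, every $a'$ with $\|a-a'\|_\infty\le1/(4K)$ is $2K$-regular.*

*Proof.* Put $q=1/f$. The reciprocal profile of $\rho a$ is $q'=\rho q+c_0$ for some constant $c_0$. If $\min q'<\min q$, then $q'<q$ in every coordinate, which contradicts $\overline{1/q'}=\overline{1/q}$. Likewise $\max q'\le\max q$.

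For the second claim, $|z(a)-z(a')|\le\|a-a'\|_\infty$, so the reciprocal profiles differ by at most $1/(2K)$. ∎

It suffices to prove our asymptotic claims along subsequences on which $\gamma\to\gamma_0$, $\lambda\to\lambda_0$, and the sign of $\lambda$ is constant. We assume this from now on.

Let $\mu$ be the semicircle law if $\gamma_0=0$. Otherwise let $\mu$ be the law of $(s-1)/\gamma_0$, where $s$ has the Marchenko–Pastur law with ratio $\gamma_0^2$. In both cases $\mu$ has variance one and compact support, with right endpoint $y_+=2+\gamma_0$. Let $y_-$ be its left endpoint. The standard formula for the Stieltjes transform gives
$$\int\frac{\mu(dy)}{y_+-y}=\frac1{1+\gamma_0},\qquad \int\frac{\mu(dy)}{y-y_-}=\begin{cases}1/(1-\gamma_0),&\gamma_0<1,\\ \infty,&\gamma_0\ge1.\end{cases}\tag{4}$$

**Lemma 3.** *Consider a subcritical model.*

*(i) With $v$ uniform on the unit sphere, the law of $Y$ is contiguous to the null. If $\lambda\to0$, their TV distance tends to zero.*

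*(ii) In probability, the empirical law of $y$ converges weakly to $\mu$, and $\max_i\operatorname{dist}(y_i,\operatorname{supp}\mu)\to0$.*

*(iii) For some constant $K$, the parameter vector $a$ is $K$-regular whp.*

*Proof.* (i) Suppose first that $|\theta|\le1$. Let $\omega$ be the inner product of two independent uniform unit vectors. Gaussian integration, as in [PWBM18], shows that the likelihood ratio has second moment $\mathbb Ee^{p\lambda^2\omega^2/2}$ in Wig and $\mathbb E(1-\theta^2\omega^2)^{-n/2}$ in Cov. Since $1-\theta^2\omega^2\ge(1-\omega^2)^{\theta^2}$, both are at most
$$\mathbb E(1-\omega^2)^{-p\lambda^2/2}=\frac{B\big(\frac12,\frac{p-1-p\lambda^2}2\big)}{B\big(\frac12,\frac{p-1}2\big)}=\frac{1+o(1)}{\sqrt{1-\lambda^2}}.$$
This proves both claims when $|\theta|\le1$.

If $\theta>1$, then $0<\gamma_0<\infty$. In this regime Onatski, Moreira and Hallin [OMH13] prove contiguity of the spiked and null eigenvalue laws for spikes in compact subsets of $[0,\gamma_0)$. Both laws of $Y$ are orthogonally invariant, so this gives (i).

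(ii) Under the null, weak convergence follows from the theorems of Wigner and of Marchenko and Pastur, and from [BY88] when $p/n\to0$. The GOE has norm $2+o(1)$ whp. With probability at least $1-2e^{-t^2/2}$, the nonzero singular values of a standard Gaussian $n\times p$ matrix lie in $[|\sqrt n-\sqrt p|-t,\ \sqrt n+\sqrt p+t]$ [DS01]. Taking $t=p^{1/4}$ excludes outliers. Part (i) transfers these facts to the spiked model.

(iii) If $\lambda_0=0$, then $\|a\|_\infty\to0$, and we apply Lemma 2 at the zero vector. Otherwise the empirical law of $a$ converges to a law $\nu$ with right endpoint $a_+$, and $\max_i a_i\to a_+$. By (4),
$$\int\frac{\nu(dx)}{a_+-x}=\begin{cases}\dfrac{1+\lambda_0\gamma_0}{\lambda_0(1+\gamma_0)},&\lambda_0>0,\\[2mm] \dfrac{1-|\lambda_0|\gamma_0}{|\lambda_0|(1-\gamma_0)},&\lambda_0<0,\ \gamma_0<1,\\[2mm] \infty,&\lambda_0<0,\ \gamma_0\ge1.\end{cases}$$
Each value exceeds one because $|\lambda_0|<1$. Hence $\int(a_++\epsilon-x)^{-1}\nu(dx)>1$ for some $\epsilon>0$. So whp $z(a)>a_++\epsilon$, and $f_i\le2/\epsilon$ for all $i$. Finally $z(a)\le\max_i a_i+1$, so $f_i\ge1/(1+\operatorname{osc}(a))$. ∎

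## 3. Steering Bingham laws

In this section $p\ge16$, and $C$ denotes constants that depend only on $K$.

**Lemma 4.** *Let $a$ be $K$-regular with profile $f$. Let $g\sim N(0,\operatorname{diag}f)$, and let $\pi^g$ be the law of $\sqrt p\,g/\|g\|$. Then $\pi_a\le C\pi^g$. Moreover, $\pi_a$ can be sampled by rejection from $\pi^g$, with acceptance probability at least $1/C$.*

*Proof.* Put $Q(x)=\frac1p\sum_ix_i^2/f_i\in[1/K,K]$. The density of $\pi_a$ is proportional to $e^{-pQ/2}$. Integrating out the radius shows that the density of $\pi^g$ is proportional to $Q^{-p/2}$. Their ratio is therefore proportional to $\psi=(Qe^{1-Q})^{p/2}\le1$.

Under $\pi^g$, we have $Q=\sum_i(g_i^2/f_i)\big/\sum_ig_i^2$. Both sums have mean $p$ and variance at most $Cp$. So $|Q-1|\le C/\sqrt p$ with probability at least $1/2$, which gives $\mathbb E\psi\ge1/C$. To sample, accept a draw from $\pi^g$ with probability $\psi$. ∎

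Let $D_{ij}=x_i\partial_j-x_j\partial_i$ be the generator of rotations in the $(i,j)$ plane. For symmetric rates $\kappa_{ij}\ge0$, put
$$\mathcal L=\frac1{2p}\sum_{i<j}\kappa_{ij}D_{ij}^2 .$$
The next lemma says that this diffusion approximately preserves the Bingham family. The error does not grow with $p$.

**Lemma 5.** *Let $a(t)$ be a smooth path of $K$-regular vectors whose profiles satisfy*
$$\dot f_i=\frac1p\sum_j\kappa_{ij}(f_j-f_i),\tag{5}$$
*where the rates may depend on $t$. Then $\pi=\pi_{a(t)}$ satisfies*
$$\|\mathcal L\pi-\partial_t\pi\|_1\le C\,\operatorname{osc}(a(t))^2\max_{i,j}\kappa_{ij}.$$

*Proof.* Put $q_i=1/f_i$ and $\xi_i=x_i^2-f_i$. On $\mathbb S$ we have $\sum_i\xi_i=0$ and $\pi\propto\exp(-\frac12\sum_i q_ix_i^2)$. Hence $D_{ij}\log\pi=(q_i-q_j)x_ix_j$, and
$$\begin{aligned}\frac{D_{ij}^2\pi}{\pi}&=(q_i-q_j)^2x_i^2x_j^2+(q_i-q_j)(x_i^2-x_j^2)\\ &=(a_i-a_j)^2\xi_i\xi_j+q_i^2(f_j-f_i)\xi_i+q_j^2(f_i-f_j)\xi_j .\end{aligned}$$
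Summing and using (5),
$$\frac{\mathcal L\pi}{\pi}=\mathcal E+\frac12\sum_iq_i^2\dot f_i\,\xi_i,\qquad \mathcal E=\frac1p\,\xi^\top M\xi,\qquad M_{ij}=\frac14\kappa_{ij}(a_i-a_j)^2 .$$

Differentiating the definition of the profile gives
$$\dot f_i=f_i^2(\dot a_i-\dot z),\qquad \dot z=\overline{f^2\dot a}\,\big/\,\overline{f^2}.\tag{6}$$
Thus $\frac12\sum_iq_i^2\dot f_i\xi_i=\frac12\sum_i\dot a_i\xi_i$. This differs from $\partial_t\log\pi$ by a quantity that does not depend on $x$. Both $\mathcal L\pi$ and $\partial_t\pi$ integrate to zero, so
$$\mathcal L\pi-\partial_t\pi=(\mathcal E-\mathbb E_\pi\mathcal E)\,\pi .$$

It remains to show that $\mathbb E_\pi|\mathcal E|\le Cm$, where $m=\max_{i,j}|M_{ij}|$. By Lemma 4 we may take $x=\sqrt p\,g/\|g\|$. Put
$$\zeta_i=g_i^2-f_i,\qquad V=\|g\|^2/p,\qquad P=I-f\mathbf 1^\top/p .$$
Then $\xi=P\zeta/V$. Every column of $P$ has $\ell_1$ norm at most 2, so the entries of $P^\top MP$ are at most $4m$ in absolute value. The $\zeta_i$ are independent and centered, with bounded fourth moments. Therefore
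$$\mathbb E(\zeta^\top P^\top MP\zeta)^2\le Cp^2m^2 .$$
Also $\mathbb EV^{-4}\le K^4\,\mathbb E(\chi_p^2/p)^{-4}\le C$. The Cauchy–Schwarz inequality finishes the proof. ∎

**Lemma 6 (steering).** *Let $a$ and $a'$ be nondecreasing. Suppose that $a$ is $K$-regular and $\|a-a'\|_\infty\le\delta\le1/(4K)$. Suppose that both vectors have oscillation at most $H$ and variance at least $s^2>0$. If $b\ge C\delta H/s^2$, then one can sample in polynomial time an orthogonal matrix $R$ such that*
$$\mathrm{TV}(R\pi_a,\ \pi_{e^{-b}a'})\le CbH^2+C(1+b)^2/p .$$

*Proof.* Consider the path
$$a(t)=e^{-bt}\big((1-t)a+ta'\big),\qquad 0\le t\le1 .$$
It is $2K$-regular by Lemma 2. Its velocity is $\dot a(t)=-b\,a(t)+w$, where $w=e^{-bt}(a'-a)$.

*Choice of rates.* Let $f$ be the profile of $a(t)$. Put $h=f-1$ and $m_2=\overline{f^2}$. Since $-a(t)$ equals $1/f$ plus a constant, (6) gives
$$\dot f_i=b\Big(f_i-\frac{f_i^2}{m_2}\Big)+u_i,\qquad u_i=f_i^2\Big(w_i-\frac{\overline{f^2w}}{m_2}\Big).$$
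Note that $\bar u=\bar h=0$. Define
$$\kappa_{ij}=\frac{b\,f_if_j}{m_2}+\frac{u_ih_j+u_jh_i+\overline{uh}}{\overline{h^2}} .\tag{7}$$
These rates satisfy (5), because
$$\frac1p\sum_jf_if_j(f_j-f_i)=m_2f_i-f_i^2,\qquad \frac1p\sum_j\big(u_ih_j+u_jh_i+\overline{uh}\big)(h_j-h_i)=u_i\,\overline{h^2}.$$

*The rates are nonnegative.* Two nondecreasing vectors have nonnegative covariance, so $\operatorname{var}(a(t))\ge e^{-2bt}s^2/2$. By (3) and the definition of $u$,
$$\overline{h^2}\ge e^{-2bt}s^2/C,\qquad \|h\|_\infty\le Ce^{-bt}H,\qquad\|u\|_\infty\le Ce^{-bt}\delta .$$
So the second term of (7) is at most $C\delta H/s^2$ in absolute value, while the first lies in $[b/C,Cb]$. If the constant in the hypothesis on $b$ is large enough, then $0\le\kappa_{ij}\le Cb$. Writing $\pi_t=\pi_{a(t)}$, Lemma 5 gives
$$\|\mathcal L\pi_t-\partial_t\pi_t\|_1\le CbH^2.\tag{8}$$

*Sampling.* Let $N=p^7$. At each time $t=0,\frac1N,\dots,\frac{N-1}N$, choose a uniformly random pair $i<j$ and a uniform sign. Rotate the $(i,j)$ plane by the angle $\pm\phi_{ij}$, where
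$$\phi_{ij}^2=\binom p2\frac{\kappa_{ij}(t)}{pN}\le\frac{Cbp}{N}.$$
Let $R$ be the product of these rotations.

Let $\mathcal T_t$ be the action of one step on densities. It is a contraction of $L^1$. We have $|D_{ij}^l\log\pi_t|\le Cp$ for $1\le l\le4$, so $\|D_{ij}^4\pi_t\|_1\le Cp^4$. In the Taylor expansion in the angle, the odd terms cancel, and we get
$$\|\mathcal T_t\pi_t-\pi_t-\mathcal L\pi_t/N\|_1\le Cb^2p^6/N^2 .$$
Also $\|\partial_t^2\pi_t\|_1\le C(1+b)^2p^2$. Together with (8), this gives
$$\|\mathcal T_t\pi_t-\pi_{t+1/N}\|_1\le \frac{CbH^2}N+\frac{C(1+b)^2p^6}{N^2}.$$
Summing over the $N$ steps proves the lemma. ∎

The next lemma provides an exact starting point when the signal lies in a known subspace.

**Lemma 7 (embedding).** *Suppose that every value taken by $a$ is taken at least $d$ times. From one sample of $\pi_a$, one can construct in polynomial time a random orthogonal matrix $R$ such that $Rx\sim\pi_a$ for every fixed $x\in\mathbb S\cap(\mathbb R^d\times\{0\})$.*

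*Proof.* Let $I_1,\dots,I_m$ be the level sets of $a$. Draw $x^\circ\sim\pi_a$ and put $\alpha_l=\|x^\circ_{I_l}\|/\sqrt p$. Independently, draw uniformly random linear isometries $J_l:\mathbb R^d\to\mathbb R^{I_l}$.

Stack the blocks $\alpha_lJ_l$ into a $p\times d$ matrix $J$. Then $J^\top J=\sum_l\alpha_l^2I_d=I_d$. Complete the columns of $J$ to an orthogonal matrix $R$.

The blocks of $Rx$ have the same norms as those of $x^\circ$. Given these norms, their directions are independent and uniform. This also describes $\pi_a$, which is invariant under orthogonal transformations within each block. ∎

## 4. Proofs of Theorems 1 and 2

The algorithms below return an arbitrary output if some rate in (7) is negative or undefined, or if rejection sampling fails $p$ times. These events will have probability $o(1)$.

### Proof of Theorem 1

Sample the target parameter vector $a^*$. Let $\rho$ be the smallest number such that every entry of $a^*$ has at least $d$ entries, including itself, within distance $\rho|\lambda|$.

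We claim that $\rho\to0$ in probability. Every open interval centered in $\operatorname{supp}\mu$ has positive mass, and finitely many such intervals of any fixed length cover the support. The claim now follows from Lemma 3(ii) and $d=o(p)$.

Put
$$\varepsilon=\rho+\tau+1/p,\qquad b=\sqrt\varepsilon,\qquad a'=e^ba^* .$$
Condition on $a^*$. By Lemma 3, outside an event of probability $o(1)$ we may assume that $\varepsilon=o(1)$, that $a^*$ is $K$-regular, and that
$$\|a^*\|_\infty\le C|\lambda|,\qquad\operatorname{var}(a^*)\ge\lambda^2/C .$$

*Step 1: rounding.* Put $\eta=e^b\varepsilon|\lambda|$. Choose a maximal $3\eta$-separated subset of the entries of $a'$. Round each entry to the nearest chosen value, breaking ties downward, and call the result $a^0$.

The vector $a^0$ is nondecreasing, and $\|a^0-a'\|_\infty\le3\eta$. Each chosen value receives all entries within distance $\eta$ of it, so it is taken at least $d$ times. Since $\|a^0-a^*\|_\infty=o(1)$, the vector $a^0$ is $2K$-regular.

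*Step 2: embedding.* Let $U$ be the input subspace. Form $O_0$ from a uniformly random orthonormal basis of $U$, followed by one of $U^\perp$. Then $O_0^\top\tilde v\in\mathbb R^d\times\{0\}$. Given $\tilde v$, the law of $O_0$ is invariant under the stabilizer of $\tilde v$.

Use Lemmas 4 and 7 to construct $R_1$ for $a^0$, and put $O_1=O_0R_1^\top$. Given $\tilde v$, we have exactly $O_1\sim F_{\tilde v}(\pi_{a^0})$.

*Step 3: the effect of noise.* Put $\tilde x=\sqrt p\,O_1^\top\tilde v$ and $x=\sqrt p\,O_1^\top v$. The angle between $v$ and $\tilde v$ is independent of $\tilde x$. Given this angle and $\tilde x$, the point $x$ is uniform among the points at that angle from $\tilde x$. Therefore
$$O_1\sim F_v(P_\tau\pi_{a^0}),$$
where $P_t$ is the Brownian semigroup. Its generator is $\mathcal L$ with all rates equal to one.

Let $f^0$ be the profile of $a^0$. With these rates, the solution of (5) is $f^t=1+e^{-t}(f^0-1)$. This is the profile of $a^t=z(a^0)-1/f^t$, which is nondecreasing and $2K$-regular. By (3), $\|a^\tau-a^0\|_\infty\le C\tau|\lambda|$. Duhamel's formula and Lemma 5 give
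$$\|P_\tau\pi_{a^0}-\pi_{a^\tau}\|_1=\Big\|\int_0^\tau P_{\tau-t}\big(\mathcal L\pi_{a^t}-\partial_t\pi_{a^t}\big)\,dt\Big\|_1\le C\tau .$$

*Step 4: steering.* Apply Lemma 6 to $a^\tau$ and $a'$, with
$$\delta=C\varepsilon|\lambda|,\qquad H=C|\lambda|,\qquad s=|\lambda|/C .$$
Its hypothesis on $b$ reads $\sqrt\varepsilon\ge C\varepsilon$, which holds for large $p$. Since $e^{-b}a'=a^*$, we obtain $R_2$ with $\mathrm{TV}(R_2\pi_{a^\tau},\pi_{a^*})\le C\sqrt\varepsilon$.

By (2), the law of $O_1R_2^\top$ is within $C\sqrt\varepsilon=o(1)$ of $F_v(\pi_{a^*})$. No bound depends on $v$, so Lemma 1 completes the proof. ∎

Above the BBP threshold this argument fails, as it must. The target then has an isolated eigenvalue, so step 1 cannot group it with $d-1$ others.

### Proof of Theorem 2

Diagonalize the input to obtain its parameter vector $a$ and a basis $O\sim F_v(\pi_a)$. Let the target have signal strength $\pm e^{-b}\lambda$. Sample its parameter vector $a^*$ independently and put $a'=e^ba^*$. We apply Lemma 6 to $a$ and $a'$, and use $OR^\top$ as the output basis.

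By Lemma 3, whp $a$ is $K$-regular, and we may take $H=C|\lambda|$ and $s=|\lambda|/C$. It remains to choose $\delta$ and $b$.

(a) In both models the limiting law is the semicircle, which is symmetric and has connected support. Hence there is $\eta_p\to0$, with $\eta_p\ge\sqrt{p/n}$, such that under both nulls all sorted eigenvalues are whp within $\eta_p$ of the corresponding semicircle quantiles. By contiguity, the same holds for all subcritical spikes.

So we may take $\delta=C\eta_p|\lambda|$ and $b=\sqrt{\eta_p}$. The error in Lemma 6 is $o(1)$, and $\epsilon_p=1-e^{-b}$.

(b) Since $\lambda\to0$, we may take $K=2$. The constants in $H$ and $s$ depend only on $c$. We may also take $\delta=C|\lambda|=o(1)$, with $C$ depending only on $c$. Thus a sufficiently large constant $b=b(c)$ satisfies the hypothesis of Lemma 6. The error is $O(\lambda^2+1/p)=o(1)$, and $c_1=e^{-b}$.

Averaging over uniform $v$ shows that the reduction maps the uniformly spiked source to the uniformly spiked target. By Lemma 3(i), each of these is within $o(1)$ of its null. ∎

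## 5. Proofs of Corollaries 1 and 2

Let $\mathcal H_k$ keep the $k$ entries of largest magnitude, and put $\|\zeta\|_{(2k)}=\max_{|I|\le2k}\|\zeta_I\|$. For $k$-sparse $u$,
$$\|\mathcal H_k(u+\zeta)-u\|\le2\|\zeta\|_{(2k)}.\tag{9}$$
Indeed, on the union of the two supports, $\mathcal H_k(u+\zeta)$ is at least as close to $u+\zeta$ as $u$ is.

**Proof of Corollary 1(a).** Suppose that the conclusion fails. Then, along a subsequence, some polynomial-time estimator outputs a unit vector $w$ with $|\langle w,v\rangle|\ge c_0$ with probability at least $q$, for constants $c_0,q>0$. By Theorem 1, we can compute such a $w$ from $U\sim\mathrm{Sub}(d,\tau)$ with probability at least $q-o(1)$.

Let $U'=U\cap\tilde v^\perp$, which is a uniformly random $(d-1)$-dimensional subspace of $\tilde v^\perp$. The projection of $w$ onto $U$ is
$$P_Uw=\langle w,\tilde v\rangle\tilde v+P_{U'}w .$$
Fix $\epsilon>0$. Since $d=o(p)$, every fixed unit vector $u$ satisfies $\mathbb P(\|P_{U'}u\|>\epsilon)\le e^{-\Omega(\epsilon^2p)}$. Take a $1/2$-net of the unit sphere of each coordinate subspace of dimension $2k$. These nets have $e^{o(p)}$ points in total. A union bound gives
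$$\sup_{\|w\|\le1}\|P_{U'}w\|_{(2k)}=o_P(1).$$

Also $\|\tilde v-v\|=o_P(1)$. By (9), normalizing $\mathcal H_k(P_Uw)$ gives loss $o(1)$ with probability at least $q-o(1)$. This contradicts PSV. ∎

**Proof of Corollary 1(b).** Split the sample into two parts of linear size, so that the first part alone has $\lambda_0>1$. Let $w$ be the top eigenvector of its matrix $Y$.

We first recall why $|\langle w,v\rangle|$ is whp bounded away from zero [P07]. In a basis with $v=e_1$, write
$$Y=\begin{pmatrix}Y_{11}&g^\top\\ g&Y'\end{pmatrix}.$$
The block $Y'$ carries no spike, and $Y_{11}\to\lambda_0$. Given $Y'$, we have $g\sim N(0,(1+\theta)(I+\gamma Y')/p)$. For fixed $x>y_+$, the Schur complement therefore satisfies
$$Y_{11}-x+g^\top(x-Y')^{-1}g\ \longrightarrow\ \lambda_0-x+(1+\lambda_0\gamma_0)\int\frac{1+\gamma_0y}{x-y}\,\mu(dy).$$
By (4), the right side tends to $(\lambda_0-1)(1+\gamma_0)>0$ as $x\downarrow y_+$. So the top eigenvalue of $Y$ exceeds that of $Y'$ by a constant. Since $\|Y\|$ is bounded whp, $|\langle w,v\rangle|$ is bounded away from zero.

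We now refine $w$, following the regression idea of [CMW13]. Let $X_2$ hold the other $m$ samples, and let $\Sigma=I+\theta vv^\top$. Write
$$X_2^\top X_2w/m-w=\theta\langle w,v\rangle v+\zeta .$$
Conditionally on $w$ and $X_2w$,
$$\zeta=\Big(\frac{\|X_2w\|^2}{m\,w^\top\Sigma w}-1\Big)\Sigma w+\frac{\|X_2w\|}{m}\,\xi,$$
where $\xi$ is a centered Gaussian vector with covariance at most $\Sigma$. Since $\theta$ is bounded, a union bound gives $\|\zeta\|^2_{(2k)}=O_P(k\log(ep/k)/n)$. Apply $\mathcal H_k$, normalize, and use (9). ∎

**Proof of Corollary 1(c).** A uniformly random subspace is $\mathrm{Sub}(d,\tau)$ with uniform $v$. Theorem 1 maps it to within $o(1)$ of the uniformly spiked model. By Lemma 3(i), a test that accepts the null whp also accepts this model whp. Planted inputs are mapped to the planted target, which the test rejects whp. ∎

**Proof of Corollary 2.** Brennan, Bresler and Huleihel [BBH18] prove the following under the planted clique conjecture (see also [BH25, Section 1.3]). For $\alpha\in(0,1)$ and $\beta<\min(\alpha,1/2)$, there is a sequence with $k=p^{\alpha+o(1)}$ and $\lambda\sqrt p=p^{\beta+o(1)}$ along which $k$-sparse spikes in $\mathrm{Wig}(\lambda)$ cannot be detected in polynomial time.

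Here $\lambda\to0$. So Theorem 2(b) transfers this hardness to $\mathrm{Cov}(2n,\pm c_1\lambda)$, where $|\theta|\sqrt n=p^{\beta+o(1)}$. Detection from $n$ samples is then hard as well.

Suppose that $\hat v$, computed from $n$ samples, had constant correlation with $v$ whp. The variance of the other $n$ samples along $\hat v$ would then differ from one by $\Omega(|\theta|)\gg n^{-1/2}$. This would give a test from $2n$ samples, a contradiction. ∎

## 6. From sparse PCA to tensor PCA

**Proof of Theorem 3.** Condition on $u$, and assume $\|u\|^2\le2n$, which holds whp. The columns of $X$ are independent, with laws $N(\sqrt\theta\,v_ju,I_n)$.

We use Gaussian cloning [BBH18]. Combine each column with $r-1$ fresh standard Gaussian vectors through an $r\times r$ orthogonal matrix whose first column is $\mathbf 1/\sqrt r$. This gives independent vectors
$$x_j^{(l)}=m_j+z_j^{(l)},\qquad m_j=\sqrt{\theta/r}\;v_ju,\qquad z_j^{(l)}\sim N(0,I_n),\qquad l=1,\dots,r .$$
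With a fresh standard Gaussian tensor $G$, output
$$T=\frac{T_1+G}{\sqrt2},\qquad T_1=\frac1{\sqrt p}\sum_{j=1}^px_j^{(1)}\otimes\cdots\otimes x_j^{(r)} .$$

Define $T_0$ like $T_1$, with $z$ in place of $x$. Then
$$T_1=\sqrt2\,\beta u^{\otimes r}+T_0+E,$$
where $E$ is a sum of $k$ independent centered terms. Since $\|m_j\|^2\le n$, we have $\mathbb E\|E\|_F^2\le k(2n)^r/p\to0$. Because $G$ is independent Gaussian noise, deleting $E$ changes the law of $T$ by at most $\mathbb E\|E\|_F=o(1)$ in TV.

It remains to replace $T_0$ by a Gaussian tensor. For any measurable set $A$, the function $w\mapsto\mathbb P(w+G\in A)$ has third derivatives along unit directions bounded by an absolute constant. The tensors $z_j^{(1)}\otimes\cdots\otimes z_j^{(r)}$ are independent, with mean zero and identity covariance. Their norms have third moment $O_r(n^{3r/2})$, as does the norm of a standard Gaussian tensor.

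Replace these tensors one at a time by standard Gaussian tensors, as in Lindeberg's method. The first- and second-order Taylor terms cancel, so $\mathbb P(T_0+G\in A)$ changes in total by
$$O_r\big(p\cdot p^{-3/2}n^{3r/2}\big)=O_r(n^{-1/2}),$$
uniformly in $A$. Thus $(T_0+G)/\sqrt2$ is within $o(1)$ of a standard Gaussian tensor. ∎

**Proof of Corollary 3.** Fix $\eta\in(0,1)$ with $\eta(1+r/2)<\epsilon$. Take
$$p=n^{3r+1},\qquad k=\lfloor\sqrt p\,n^{-\eta}\rfloor,\qquad k_0=\lfloor n^{1/2-\eta/2}\rfloor,\qquad\theta=kn^{-1/2-\eta}.$$

For some $\mu_0\asymp(\log p)^{-1/2}$, the Gaussian rejection kernel of [BBH18] maps $\mathrm{Bern}(1)$ to $N(\mu_0,1)$ and $\mathrm{Bern}(1/2)$ to $N(0,1)$. It runs in polynomial time and has TV error $O(p^{-3})$.

Apply it to each entry of the bipartite adjacency matrix, and multiply on the left by a Haar orthogonal matrix. In the planted case this gives, up to $o(1)$ in TV,
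$$X'=\mu_0\sqrt{k_0k}\;wv^\top+Z,$$
where $w$ is a uniform unit vector and $v=\mathbf 1_S/\sqrt k$.

Draw $\chi$ distributed as $\|N(0,I_n)\|$, and put $s=\chi\sqrt{\theta/(\mu_0^2k_0k)}$. Then $s\le1$ whp. With fresh Gaussian noise $Z'$, the matrix $sX'+\sqrt{1-s^2}\,Z'$ has the form $\sqrt\theta\,uv^\top+Z$, with $u=\chi w\sim N(0,I_n)$. In the null case it is standard Gaussian.

Theorem 3 now produces pure noise in the null case, and tensor PCA with $\beta\asymp n^{-r/4-\eta(1+r/2)}$ in the planted case. Adding noise lowers $\beta$ to $n^{-r/4-\epsilon}$. ∎
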